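\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{ques}[theo]{Question}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\def\G{\Gamma}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\V{{\mathcal V}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Mod{{\rm Mod}}
\def\ev{{\rm ev}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}

\begin{document}

\title{On the linear representations of K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective surface whose algebraic fundamental group is infinite, although every linear representation of its fundamental group, over any field, has finite image. For each odd prime $p$ we also construct a surface whose fundamental group has linear representations with infinite image in characteristic $p$ and in no other characteristic. The latter groups satisfy the Carlson--Toledo conjecture, thanks to a class coming from algebraic $K$-theory.
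\end{abstract}

\maketitle

\section{Introduction}

This paper is about fundamental groups of compact K\"ahler manifolds (K\"ahler groups), and about how much of them is visible through linear representations. All representations are finite dimensional.

Many of the general theorems on these groups take a representation with infinite image as their input. This is so for non-Abelian Hodge theory \cite{Si}, for the linear Shafarevich theorems \cite{Ey,EKPR,DY}, and for the existence of symmetric differentials \cite{BKT}. It is also so for the work of Klingler, Koziarz and Maubon \cite{KKM} on the conjecture of Carlson and Toledo, which asserts that an infinite K\"ahler group has a finite index subgroup with $H^2(\,\cdot\,,\R)\neq0$. Both \cite{KKM} and \cite{BKT} observe that all the infinite K\"ahler groups known at the time had a complex representation with infinite image. These include the groups of Toledo \cite{To}, which are not residually finite.

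The closest earlier result is due to Hu and Wu \cite{HW}, who recently found projective surfaces with infinite fundamental group and trivial profinite completion. By Malcev's theorem such a group has no nontrivial linear representation, because it has no nontrivial finite quotient. The algebraic fundamental group of these surfaces is trivial, so the following question remains.

\begin{ques}\label{question}
Let $X$ be a smooth complex projective variety whose algebraic fundamental group is infinite. Does $\pi_1(X)$ have a representation with infinite image over $\C$, or at least over some field?
\end{ques}

Our first result is that the answer is no.

\begin{theo}\label{main}
There is a smooth complex projective surface $X$ with connected finite \'etale covers of arbitrarily large degree, such that every linear representation of $\pi_1(X)$, over any field, has finite image.
\end{theo}

One might still expect a representation with infinite image in positive characteristic to force one over $\C$. The positive characteristic results of \cite{BKT,DY} would then concern no new varieties. This is false as well.

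\begin{theo}\label{charp}
For every odd prime $p$ there is a smooth complex projective surface $X$ such that:
\begin{itemize}
\item[(a)] $\pi_1(X)$ has a representation with infinite image over the field $\F_p(x,y)$;
\item[(b)] every representation of $\pi_1(X)$ over a field of characteristic different from $p$ has finite image;
\item[(c)] $H^2(\pi_1(X),\R)\neq0$.
\end{itemize}
\end{theo}

By (b), the class in (c) comes neither from a non-rigid complex representation nor from a variation of Hodge structure, the two finite dimensional sources of classes in \cite{KKM}. It comes from the symbol $\{x,y\}\in K_2(\F_p(x,y))$.

\begin{rema}
We do not determine whether the group of Theorem~\ref{main} satisfies the Carlson--Toledo conjecture. Nor do we prove that our groups are residually finite, only that their profinite completions are infinite.
\end{rema}

Both theorems follow from one construction, which can be iterated. For $\ell$ equal to $0$ or to a prime, call a group \emph{$\ell$-finite} if all its representations over fields of characteristic $\ell$ have finite image.

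\begin{theo}\label{transfer}
Let $Z$ be a smooth complex projective surface with $H_1(Z,\Z)$ finite, and let $p$ be an odd prime. There is a smooth complex projective surface $X$ such that:
\begin{itemize}
\item[(a)] $\pi_1(X)$ is $\ell$-finite for every $\ell\neq p$, including $\ell=0$;
\item[(b)] $\pi_1(X)$ is $p$-finite if and only if $\pi_1(Z)$ is;
\item[(c)] if $\pi_1(Z)$ has infinite profinite completion, so does $\pi_1(X)$.
\end{itemize}
\end{theo}

The group $\pi_1(X)$ is the fundamental group of a compactified space of branched double covers of the curves of a pencil on $Z$, with a level structure in characteristic $p$. Up to finite index it is a quotient of a surface braid group. It acts on the homology of the double covers, with coefficients in any local system of characteristic $p$ on $Z$. We show that it contains large subgroups of finite exponent, and that they control all its representations.

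Several of the ideas have earlier sources. Cyclic covers were used to represent fundamental groups of discriminant complements by Carlson and Toledo \cite{CT}. Projective groups were obtained by killing powers of vanishing cycles by Bogomolov and Katzarkov \cite{BK}. Our braid relations were suggested by the presentations of finite symplectic groups due to Assion \cite{As} and Wajnryb \cite{Wa}, and by the description of the kernel of the integral Burau representation due to Brendle, Margalit and Putman \cite{BMP}. We do not use these results. The commutator computation of Section~\ref{model} is modelled on the usual ones in Steinberg groups.

\section{What does Question~\ref{question} mean?}

\subsection{In terms of finite covers}\label{covers}

By restriction and induction, a group is $\ell$-finite if and only if a given finite index subgroup is. So if $\pi_1(X)$ is $0$-finite, then every finite \'etale cover of $X$ has $b^1=0$, and all complex or $\ell$-adic local systems on it have finite monodromy. In particular the period maps of all variations of Hodge structure on these covers are constant. Theorem~\ref{main} says that there can nevertheless be an infinite tower of covers.

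We use three classical facts on linear groups over an arbitrary field \cite{We}. A finitely generated linear group is residually finite (Malcev). A linear group of finite exponent not divisible by the characteristic is finite (Burnside). A finitely generated linear torsion group is finite (Schur).

\subsection{In terms of subvarieties}

Finiteness of a representation can be tested on the components of a suitable subvariety. This principle is well known, see \cite{LR,Ey,DY}. We include the version we need.

\begin{lemma}\label{string}
Let $Y$ be a smooth projective variety, and let $E\subset Y$ be a connected algebraic subset such that $\pi_1(E)\to\pi_1(Y)$ is onto. Let $\rho$ be a representation of $\pi_1(Y)$ over any field. If $\rho$ has finite image on the fundamental group of a desingularization of each irreducible component of $E$, then $\rho$ has finite image.
\end{lemma}

\begin{proof}
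Suppose the image is infinite. The hypotheses persist when we replace $Y$ by a connected finite \'etale cover and $E$ by its preimage. So we may assume that the Zariski closure $G$ of the image is connected. We first produce an isometric action of $\pi_1(Y)$ without fixed point on a nonpositively curved space, and an equivariant pluriharmonic map $u$ from the universal cover $\tilde Y$ to that space.

If $G$ is solvable, the image is an infinite finitely generated solvable group. After a further finite cover it surjects onto $\Z$. We take for $u:\tilde Y\to\R$ a primitive of the corresponding harmonic $1$-form.

Otherwise $G$ has an adjoint simple quotient $G'$, in which the image is Zariski dense and defined over a finitely generated field $k$. The characteristic polynomial of the adjoint representation takes infinitely many values on the image. Only finitely many roots of unity have bounded degree over $k$, so some element has an eigenvalue $\lambda$ which is not a root of unity. By \cite[Lemma 4.1]{Ti}, $k(\lambda)$ embeds in a local field in which $|\lambda|\neq1$. The action on the associated symmetric space or Bruhat--Tits building has no fixed point. Since the image is Zariski dense, an equivariant pluriharmonic map exists by \cite{Co,Sa} in the first case and by \cite{GS} in the second.

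The pull-back of $u$ by a holomorphic map from a projective manifold is again pluriharmonic (for buildings, see \cite[\S3.3]{Ey}). On a desingularized component of $E$ the monodromy is finite, so the pull-back descends to a compact cover and is constant. Thus $u$ is constant on each irreducible component of the preimage of $E$ in $\tilde Y$. This preimage is connected and invariant under $\pi_1(Y)$, so its image is a fixed point. This is a contradiction.
\end{proof}

\section{Quotients of surface braid groups}\label{braids}

From now on $p$ is an odd prime.

\subsection{Half-twists and pushes}\label{pushes}

We refer to \cite{FM} for background. Let $C$ be a closed oriented surface of genus $g\geq2$, and let $D\subset C$ be a set of $n\geq12$ points. The braid group $B$ is the fundamental group of the space of $n$-point subsets of $C$. By Birman's exact sequence it is the kernel of the map of mapping class groups $\Mod(C,D)\to\Mod(C)$.

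An \emph{arc} is an embedded segment $e\subset C$ which meets $D$ exactly in its two endpoints. We write $\sigma_e$ for the half-twist along $e$, and $T_c$ for the Dehn twist about a simple closed curve $c\subset C\setminus D$.

Adding up the tracks of the points gives a surjection $h:B\to H_1(C,\Z)$. Its kernel $B^0$ is generated by the half-twists. Indeed ${\rm Sym}^nC$ is a manifold with fundamental group $H_1(C,\Z)$, and the half-twists are the meridians of its diagonal. The same holds for braids in the complement of a disc. We set $B^\ev=h^{-1}(2H_1(C,\Z))$.

\begin{defi}
A homomorphism from $B^\ev$ to a group is \emph{admissible} if it kills the following elements:
\begin{itemize}
\item $\sigma_e^p$, for every arc $e$;
\item $T_c^2$, for every $c$ bounding a disc with an odd number of points of $D$;
\item $T_c^p$, for every $c$ bounding a disc with an even number of points of $D$.
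\end{itemize}
\end{defi}

Let $e$ be an arc, and let $D'$ be the set of the $n-2$ points of $D$ not on $e$. Let $\Phi_e\subset B$ be the group of mapping classes which preserve $e$ and become trivial in $\Mod(C,D')$. Its elements are obtained by pushing $e$ around $C\setminus D'$. Collapsing $e$ to a point $*$, we get a central extension
$$1\longrightarrow\la\sigma_e\ra\longrightarrow\Phi_e\longrightarrow\pi_1(C\setminus D',*)\longrightarrow1.$$
Let $c$ be a simple loop at $*$. Let $c',c''$ bound an annulus around $c$ which contains $e$ and no point of $D'$. Then
\begin{equation}\label{push}
T_{c'}T_{c''}^{-1}\in\Phi_e\ \text{ is a lift of }\ c^{\pm1}.
\end{equation}

Let $N_e$ be the kernel of $\Phi_e\to\pi_1(C)$. It is normalized by every braid supported away from $e$. Pushing $e$ along a loop $\gamma$ gives a braid with $h=2[\gamma]$. Hence
\begin{equation}\label{even}
N_e\subset B^0\qquad\text{and}\qquad B^\ev=B^0\,\Phi_e .
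\end{equation}

\subsection{A subgroup of finite exponent}\label{model}

\begin{prop}\label{exponent}
Let $\rho$ be admissible and let $e$ be an arc. Then $\rho(N_e)$ has a subgroup of index at most $2$ which is locally finite and whose exponent is a power of $p$.
\end{prop}

\begin{proof}
Since $\rho(\sigma_e)$ is central in $\rho(\Phi_e)$ and has order dividing $p$, we may work in $G=\rho(\Phi_e)/\la\rho(\sigma_e)\ra$. This is a quotient of $\pi_1(C\setminus D',*)$. Put $m=n-2\geq10$.

A \emph{meridian} is a loop which follows a path from $*$ to a point of $D'$, turns once around this point and comes back. It is \emph{simple} if the path is embedded. The image $N$ of $N_e$ in $G$ is generated by the meridians.

If a simple loop $c$ bounds a disc containing $k$ points of $D'$, the two curves in \eqref{push} bound discs containing $k$ and $k+2$ points of $D$. So $c^2=1$ in $G$ if $k$ is odd, and $c^p=1$ if $k$ is even. Take $k=1,2,3$. We find that all meridians have square $1$. Moreover, if $a,b,b'$ are simple meridians around three distinct points, along paths which meet only at $*$, then
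\begin{equation}\label{triple}
(bb')^p=1\qquad\text{and}\qquad a\,(bb')\,a^{-1}=(bb')^{-1}.
\end{equation}
The second relation is $(abb')^2=1$, which for involutions does not depend on the order of the factors.

\smallskip
\emph{Step 1: untangling.} Let $S$ be the complement of the interior of a disc having $*$ on its boundary. We claim that the meridian along any path $\alpha$ in $S$ is a product of an odd number of simple meridians in $S$.

Put $\alpha$ in general position and argue by induction on the number of double points. Write $\alpha=\alpha_1\alpha_2\alpha_3$, where $\alpha_1$ and $\alpha_2$ end at the same double point, and $\alpha_3$ meets no further double point. Pull the strand $\alpha_1\alpha_2$ at the junction of $\alpha_1$ and $\alpha_2$ along $\alpha_3$, and across the endpoint of $\alpha_3$. This gives a path $\alpha'$ with one double point less. The path $\alpha''=\alpha_1\alpha_3$ also has fewer double points than $\alpha$. The three meridians satisfy $a=(a'')^{\pm1}a'(a'')^{\mp1}$, which proves the claim.

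\smallskip
\emph{Step 2: commutation rules.} Choose a disc $\Omega\supset D'$ with $*\in\partial\Omega$. Choose embedded paths in $\Omega$ from $*$ to the $m$ points, meeting only at $*$, and number them in the order in which they leave $*$. We call these data a \emph{system}. Let $a_1,\dots,a_m$ be the meridians, and put $v_j=a_ja_{j+1}$. Let $F\subset G$ be the group of loops in the complement of the interior of $\Omega$. For $s\in F$ write $v^s=svs^{-1}$.

By \eqref{triple} we have $v_j^p=1$, and $a_i$ inverts $v_j$ for $i\neq j,j+1$. The involutions $a_j$ and $a_{j+1}$ also invert $v_j$. So the group $A$ generated by the $v_j$ is Abelian. It contains all the products $a_ia_k$.

Let $S_j$ be the complement of a thin disc which has $*$ on its boundary and contains the paths $j$ and $j+1$. By Step 1 and \eqref{triple}, every meridian along a path in $S_j$ inverts $v_j$. The loops of $F$, the loops $a_i$ with $i\neq j,j+1$, and the boundary loop $v_j$ all lie in $S_j$. Therefore
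\begin{equation}\label{invert}
a_i^s\ \text{ and }\ (v_ja_iv_j^{-1})^s\ \text{ invert }v_j\qquad(s\in F,\ i\neq j,j+1).
\end{equation}
The product of the two elements in \eqref{invert} is $(v_j^s)^{-2}$. As $p$ is odd, it follows that $v_j^s$ commutes with $v_j$. By \eqref{invert} again, $v_j$ commutes with $v_i^s$ for $|i-j|\geq2$, and with $(a_{j-1}a_{j+2})^s=(v_{j-1}v_jv_{j+1})^s$. Conjugating by $F$, we obtain for all $s,t\in F$:
\begin{equation}\label{commute}
v_j^s\ \text{ commutes with }\ v_i^t\ \ (i\neq j\pm1)\ \text{ and with }\ (v_{j-1}v_{j+1})^t .
\end{equation}

\smallskip
\emph{Step 3: the group $M$ generated by all the $v_j^s$ is normal in $G$, nilpotent, and of exponent dividing $p$.} A commutator $[x,y]=xyx^{-1}y^{-1}$ is unchanged when $x$ is multiplied on the right by an element commuting with $y$. The same holds with $x$ and $y$ exchanged. So for $j\leq m-6$, \eqref{commute} gives
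\begin{align*}
[v_j^s,v_{j+1}^t]&=[(v_{j+2}^s)^{-1},v_{j+1}^t]=[(v_{j+2}^s)^{-1},(v_{j+3}^t)^{-1}]\\
&=[v_{j+4}^s,(v_{j+3}^t)^{-1}]=[v_{j+4}^s,v_{j+5}^t].
\end{align*}
The first expression commutes with all $v_i^r$, $r\in F$, for $i\notin[j-1,j+2]$. The last one commutes with all $v_i^r$ for $i\notin[j+3,j+6]$. So this element is central in $M$. Since $m\geq10$, every commutator $[v_i^s,v_{i+1}^t]$ occurs at one end of such a chain of equalities.

Thus all commutators of generators are central, and $M$ is nilpotent of class at most $2$. Its generators have order dividing the odd prime $p$, so its exponent divides $p$.

The group $G$ is generated by $F$ and the $a_i$, and $F$ normalizes $M$. Given a generator $v_j^s$, choose $k\neq j,j+1$. Then $a_k$ inverts $v_j^s$ by \eqref{invert}, and $a_i=(a_ia_k)a_k$ with $a_ia_k\in A\subset M$. Hence $a_iv_j^sa_i^{-1}\in M$, and $M$ is normal.

\smallskip
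\emph{Step 4: conclusion.} Let $M'\subset N$ be generated by the groups $M$ attached to all systems. Fix a simple meridian $b$, and let $S$ be the complement of a thin disc around its path. If $b'$ is a simple meridian in $S$, the paths of $b$ and $b'$ are consecutive paths of some system. So $b'=b$ in $G/M'$. By Step 1, every meridian along a path in $S$ equals $b$ in $G/M'$.

The loops in $S$ generate $G$, and conjugation by them preserves the set of these meridians. So $b$ is central in $G/M'$, and all meridians are equal to $b$ there. This conclusion amounts to finitely many relations: $b$ commutes with a finite generating set of $G$, and $b$ equals one chosen meridian around each point of $D'$. These relations already hold modulo a product $M_1\cdots M_r$ of finitely many of the groups $M$. This product has index at most $2$ in $N$. By Step 3 it is locally finite, and its exponent divides $p^r$.
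\end{proof}

\subsection{Braids supported outside a disc}

Let $\Omega\subset C$ be a disc containing exactly three points of $D$, none on its boundary. Let $H_\Omega$ be the group generated by the half-twists along arcs disjoint from $\Omega$. By Section~\ref{pushes}, it is the group of all braids supported outside $\Omega$ on which $h$ vanishes.

\begin{prop}\label{outside}
Let $\rho$ be admissible, and suppose that $\rho(N_e)$ is finite for every arc $e$. Then $\rho(H_\Omega)$ is finite for every such disc $\Omega$. In particular, the braid group of any disc containing at most $n-3$ points has finite image.
\end{prop}

\begin{proof}
Let $x_1,x_2,x_3$ be the points in $\Omega$. Let $\sigma_1,\sigma_2$ be the standard generators of the braid group of $\Omega$, with $\sigma_1=\sigma_e$ for an arc $e$ from $x_1$ to $x_2$. Put $J=\la\sigma_1,\sigma_2,N_e\ra$. We first show that $\rho(H_\Omega)\subset\rho(J)$.

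Let $\gamma$ be an arc which starts at $x_3$, is otherwise disjoint from the arcs of $\sigma_1$ and $\sigma_2$, and crosses $\partial\Omega$ exactly once. Put $\sigma_3=\sigma_\gamma$. Then $\sigma_1,\sigma_2,\sigma_3$ are the standard generators of the braid group of a disc with four points. Let $z$ be the full twist of this disc, which commutes with them.

By \eqref{push}, $z\sigma_3^{-2}\in N_e$. So the group $J_0=\la\sigma_1,\sigma_2,z\sigma_3^{-2}\ra$ is contained in $J$, and $\sigma_3^2\in J_0z$. In the braid group on four strands we have
$$(\sigma_1^{-1}\sigma_2^{-1}\sigma_3^2\sigma_2\sigma_1)\,(\sigma_2^{-1}\sigma_3^2\sigma_2)\,\sigma_3^2
=\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3=(\sigma_1\sigma_2)^{-3}z .$$
The left side lies in $J_0z^3$ and the right side in $J_0z$. Hence $z^2\in J_0$, and so $\sigma_3^4\in J_0$. Since $\rho(\sigma_3)^p=1$, we get $\rho(\sigma_\gamma)\in\rho(J)$.

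Now let $\beta$ be an arc disjoint from $\Omega$. Choose $\gamma$ as above, meeting $\beta$ only in a common endpoint. Then $\gamma'=\sigma_\beta(\gamma)$ is of the same kind as $\gamma$, and the braid relation gives $\sigma_\beta=\sigma_\gamma\sigma_{\gamma'}\sigma_\gamma^{-1}$. This proves that $\rho(H_\Omega)\subset\rho(J)$.

The group $H_\Omega$ commutes with $\sigma_1,\sigma_2$ and normalizes $N_e$. As $\rho(N_e)$ is finite, a finite index subgroup of $\rho(H_\Omega)$ centralizes $\rho(J)$. This subgroup is then central in $\rho(H_\Omega)$. A group whose centre has finite index has a finite commutator subgroup.

It remains to bound the Abelianization. The braids supported outside $\Omega$ act transitively on the isotopy classes of arcs outside $\Omega$. The stabilizer of an arc surjects onto $H_1(C,\Z)$, as one sees by pushing a third point. So $H_\Omega$ acts transitively too, and its generators are conjugate in $H_\Omega$. The Abelianization of $\rho(H_\Omega)$ therefore has order dividing $p$.

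Finally, a disc with at most $n-3$ points is disjoint from some $\Omega$.
\end{proof}

\section{Double covers of the curves of a pencil}

\subsection{Inertia elements}

Let $U$ be a smooth quasi-projective variety. Consider holomorphic maps from a punctured disc to $U$ which extend over the puncture as maps to a projective compactification. An \emph{inertia element} of $\pi_1(U)$ is the image of a small positive circle under such a map, joined to the base point by any path. We use the following standard facts.
\begin{itemize}
\item Conjugates and positive powers of inertia elements are inertia elements, and morphisms of varieties preserve inertia elements.
\item The inertia elements of a connected finite \'etale cover of $U$ are those of $U$ which lie in the corresponding subgroup.
\item If $\bar U$ is a smooth projective compactification, then $\pi_1(U)\to\pi_1(\bar U)$ is onto, and its kernel is generated by the inertia elements.
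\item If $\bar U\setminus U$ is a normal crossing divisor, each inertia element is conjugate into one of finitely many \emph{local groups}. These are generated by the commuting meridians of the branches through a point of the boundary.
\end{itemize}

\subsection{The parameter space}\label{parameter}

Let $Z$ be as in Theorem~\ref{transfer}, and put $\pi=\pi_1(Z)$. Blow up the base points of a Lefschetz pencil of curves of genus $g\geq2$. This does not change $\pi$, so we may assume that there is a Lefschetz fibration $Z\to\P^1$ with a section.

Let $T\subset\P^1$ be the set of regular values and let $C$ be a smooth fibre. Choose standard generators of $\pi_1(T)$, one around each critical value. Each generator $\tau$ has a vanishing cycle $\delta_\tau\subset C$. The map $\pi_1(C)\to\pi$ is onto, and its kernel is normally generated by the $\delta_\tau$.

Fix an even integer $n\geq2g+10$. Let $U'$ be the smooth quasi-projective variety of pairs $(t,D)$, where $t\in T$ and $D$ is a reduced divisor of degree $n$ on the fibre $C_t$. As base point we take a general divisor $D$ on $C$, and we use the notation of Section~\ref{braids}. There is an exact sequence
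$$1\longrightarrow B\longrightarrow\pi_1(U')\longrightarrow\pi_1(T)\longrightarrow1 .$$
Since $B$ injects in $\Mod(C,D)$, the monodromy embeds $\pi_1(U')$ in the product $\pi_1(T)\times\Mod(C,D)$.

The half-twists are inertia elements of $U'$. So are the twists $T_c$ about boundaries of discs. Both are obtained by letting points collide in a local coordinate on $C$.

There is a second kind of inertia element. Let $c\subset C\setminus D$ be a simple closed curve isotopic \emph{in $C$} to $\delta_\tau$. Then
$$\theta_c=(\tau,T_c)$$
is an inertia element of $U'$. To see this, transport $(C,D,c)$ to a fibre close to the singular one. By an isotopy, bring $c$ to the vanishing cycle near the node, and bring the points of $D$ onto disjoint local sections through smooth points of the singular fibre. These sections give the required punctured disc.

The double covers of $C$ branched exactly along $D$ correspond to the classes $\eps\in H^1(C\setminus D,\Z/2)$ taking the value $1$ on all meridians. Since $n$ is even, these classes form a torsor under $H^1(C,\Z/2)$. A braid $b$ acts on this torsor by adding the Poincar\'e dual of $h(b)$. So the triples $(t,D,\eps)$ form a connected finite \'etale cover $U\to U'$.

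Fix $\eps$ and let $\Pi=\pi_1(U)$ be its stabilizer. We have an exact sequence
\begin{equation}\label{Pi}
1\longrightarrow B^\ev\longrightarrow\Pi\longrightarrow\pi_1(T)\longrightarrow1 .
\end{equation}
For $c$ as above, put $k(c)=p$ if $\eps(c)=0$, and $k(c)=2$ if $\eps(c)=1$. Then $\theta_c^{k(c)}\in\Pi$. Moving $c$ across a point of $D$ changes $\eps(c)$, so both values of $k(c)$ occur for each $\tau$.

\subsection{Monodromy in characteristic $p$}

Let $V$ be a representation of $\pi$ over a field of characteristic $p$, and let $\V$ be the associated local system on $Z$. Let $C'\to C$ be the double cover defined by $\eps$. Pull $\V$ back to $C'$, and let
$$H_V=H_1(C',\V)^-$$
be the subspace on which the covering involution acts by $-1$. Locally on $U$ the double covers form a family mapping to $Z$, unique up to the involution. We therefore get a monodromy representation
$$\phi_V:\Pi\longrightarrow\GL(H_V)/\{\pm1\}.$$
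The target is a linear group, since it acts faithfully on $H_V\otimes H_V$.

Let $K\subset\Pi$ be the intersection of the kernels of all the $\phi_V$. By Malcev's theorem, $\Pi/K$ is residually finite.

\begin{lemma}\label{monodromy}
\begin{itemize}
\item[(i)] The meridian of each boundary divisor of a smooth compactification of $U$ has finite order in $\Pi/K$.
\item[(ii)] The map $B^\ev\to\Pi/K$ is admissible, and the elements $\theta_c^{k(c)}$ lie in $K$.
\item[(iii)] For each arc $e$, the space $H_V$ contains a copy of $V$ preserved by $\Phi_e$. Up to sign, $\Phi_e$ acts on it through the surjection $\Phi_e\to\pi_1(C)\to\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma\subset C'$ be an oriented simple closed curve along which $\V$ is trivial. A class $\xi\in H_1(C',\V)$ has an intersection number $\la\xi,\gamma\ra\in H^0(\gamma,\V)$.

Suppose that the monodromy of a loop is a product $\prod T_{\gamma_i}^{m_i}$ about disjoint curves of this kind, and that $\V$ is transported trivially outside annuli around them. The Picard--Lefschetz formula gives its action:
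\begin{equation}\label{PL}
\xi\longmapsto\xi+\sum_i m_i\,\la\xi,\gamma_i\ra\otimes\gamma_i .
\end{equation}
This has the form $1+\nu$ with $\nu^2=0$, so its $p$-th power is the identity.

(i) Take an algebraic curve transverse to the boundary divisor. After a finite base change, the family of maps $C'\to Z$ over this curve extends to a family of nodal curves mapping to $Z$, by stable reduction. The local system $\V$ is defined on the total space of this family. So a power of the meridian, independent of $V$, acts by a formula \eqref{PL}.

(ii) A half-twist lifts to the Dehn twist about the preimage of its arc, so \eqref{PL} applies to it. Now let $c$ bound a disc, or be isotopic in $C$ to a vanishing cycle, and consider the element $T_c$ or $\theta_c$. In both cases $\V$ is trivial along $c$. It is transported trivially outside an annulus around $c$; in the second case this is because the fibration is smoothly trivial away from the node.

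If $\eps(c)=0$, then $T_c$ lifts to the product of the twists about the two lifts of $c$, and its $p$-th power acts trivially. If $\eps(c)=1$, then $T_c^2$ lifts to the twist about the connected preimage $\gamma$ of $c$. The involution preserves $\gamma$, its orientation, and the sections of $\V$ along it. Hence $\la\xi,\gamma\ra=0$ for $\xi\in H_V$, and the action is trivial. When $c$ bounds a disc, $\eps(c)$ is the parity of the number of points inside. This proves (ii).

(iii) The preimage $\tilde e$ of $e$ is a simple closed curve whose orientation is reversed by the involution. So $v\mapsto v\otimes\tilde e$ maps $V$ to $H_V$. If an arc $e'$ meets $e$ only in a common endpoint, then $\tilde e$ and $\tilde e'$ cross once, and $\la v\otimes\tilde e,\tilde e'\ra=\pm v$. The map is therefore injective. Pushing $e$ along a loop brings $\tilde e$ back to itself up to orientation, and transports $v$ along the loop.
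\end{proof}

\subsection{The surface $X$}

Let $K_1\subset K$ be the subgroup generated by the inertia elements of $\Pi$ which lie in $K$. It is normal in $\Pi$. We set
$$\G=\Pi/K_1 .$$
All the $\phi_V$ factor through $\G$. By Lemma~\ref{monodromy}(ii) and Section~\ref{parameter}, the map $B^\ev\to\G$ is admissible, and $\theta_c^{k(c)}=1$ in $\G$.

\begin{prop}\label{projective}
A finite index subgroup of $\G$ is the fundamental group of a smooth projective surface $X$.
\end{prop}

\begin{proof}
Choose a normal crossing compactification of $U$. By Lemma~\ref{monodromy}(i), its local groups have finite images in $\Pi/K$. This group is residually finite. So there is a normal subgroup $\Pi_1\supset K$ of finite index in $\Pi$ such that $\Pi_1/K$ meets these finitely many images trivially. An inertia element then lies in $\Pi_1$ if and only if it lies in $K$.

Let $U_1\to U$ be the cover defined by $\Pi_1$. Any smooth projective compactification of $U_1$ has fundamental group $\Pi_1/K_1$. By the Lefschetz hyperplane theorem, so does a general complete intersection surface $X$ in it.
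\end{proof}

We write $\bar H$ for the image in $\G$ of a subgroup $H\subset\Pi$.

\begin{lemma}\label{vanishing}
For each arc $e$, the surjection $\pi_1(C)=\Phi_e/N_e\to\bar\Phi_e/\bar N_e$ factors through $\pi$. Moreover $\bar B^0$ has finite index in $\G$.
\end{lemma}

\begin{proof}
Fix $\tau$. Choose an annulus which contains $e$ and no other point of $D$, and whose core is isotopic in $C$ to $\delta_\tau$. Its boundary curves $c',c''$ have the same value of $\eps$; put $k=k(c')=k(c'')$. The elements $\theta_{c'}$ and $\theta_{c''}$ commute, so
$$(T_{c'}T_{c''}^{-1})^k=\theta_{c'}^k\,\theta_{c''}^{-k}=1\quad\text{in }\G.$$
By \eqref{push}, $\delta_\tau^k=1$ in $\bar\Phi_e/\bar N_e$. Moving the annulus across a point of $D$, we obtain this for both $k=2$ and $k=p$. Hence $\delta_\tau=1$ there, which is the first assertion.

By \eqref{Pi}, $\G/\bar B^\ev$ is a quotient of $\pi_1(T)$. In it we have $\tau^2=\tau^p=1$ for every generator $\tau$, so it is trivial. Thus $\G/\bar B^0$ is a quotient of $B^\ev/B^0$, and is Abelian. By \eqref{even} it is also a quotient of $\bar\Phi_e/\bar N_e$, hence of $\pi$. It is finite because $H_1(Z,\Z)$ is.
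\end{proof}

\section{Representations of the group $\G$}

\subsection{Finiteness of the image: proof of Theorem~\ref{transfer}}

By Section~\ref{covers} and Proposition~\ref{projective}, it is enough to prove the three assertions for $\G$.

By Lemma~\ref{monodromy}(iii), the image of $\pi$ in $\GL(V)/\{\pm1\}$ is a subquotient of $\phi_V(\G)$. So if $\pi$ is not $p$-finite, neither is $\G$. If $\pi$ has arbitrarily large finite quotients, apply this to their regular representations over $\F_p$. The groups $\phi_V(\G)$ are then finite of unbounded order, which proves (c).

What remains of (a) and (b) is the following statement.

\begin{prop}\label{finite}
Let $\rho$ be a representation of $\G$ over a field of characteristic $\ell$. Suppose that $\ell\neq p$, or that $\ell=p$ and $\pi$ is $p$-finite. Then $\rho$ has finite image.
\end{prop}

\begin{proof}
We may assume that the field is algebraically closed. We also write $\rho$ for the induced representation of $\Pi$.

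\smallskip
\emph{Step 1: $\rho(N_e)$ is finite for every arc $e$.} If $\ell\neq p$, this follows from Proposition~\ref{exponent} and Burnside's theorem.

Suppose $\ell=p$. The Zariski closure $A$ of $\rho(N_e)$ has finite exponent by Proposition~\ref{exponent}, and it is normalized by $\rho(\Phi_e)$. The quotient of the normalizer of $A$ by $A$ is a linear algebraic group. By Lemma~\ref{vanishing}, the image of $\Phi_e$ in it is a quotient of $\pi$, hence is finite. So $\rho(\Phi_e)$ is a finitely generated linear torsion group, and it is finite by Schur's theorem.

In both cases, Proposition~\ref{outside} now applies to $\rho$.

\smallskip
\emph{Step 2: passing to a linear system.} Let $|D|\simeq\P^{n-g}$ be the complete linear system of $D$ on $C$, and let $|D|^\circ$ be its open set of reduced divisors. It is a general fibre of the Abel--Jacobi map on reduced divisors of degree $n$. This map is smooth and surjective, with connected fibres. By Nori's lemma \cite[Lemma 1.5]{No}, the image of $\pi_1(|D|^\circ)$ in $B$ is the kernel of the induced map on fundamental groups, which is $B^0$.

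In particular $|D|^\circ$ lifts to $U$. Let $Y^\circ\to|D|^\circ$ be the connected finite cover defined by the preimage of $\Pi_1$. Choose a smooth projective compactification $Y$ such that this cover extends to a morphism $q:Y\to|D|$. The inertia elements of $Y^\circ$ map to inertia elements in $\Pi_1$, which are trivial in $\G$. So $\rho$ induces a representation of $\pi_1(Y)$, whose image has finite index in $\rho(B^0)$. By Lemma~\ref{vanishing}, it suffices to prove that this image is finite.

Consider two kinds of open subsets $W\subset|D|$, where points are counted with multiplicity.
\begin{itemize}
\item[(1)] Given disjoint open discs $\Omega_i\subset C$ and integers $k_i\leq n-3$ with sum $n$, let $W$ be the set of divisors having $k_i$ points in $\Omega_i$.
\item[(2)] Given a closed disc $\Omega\subset C$, let $W$ be the set of divisors having three points in the interior of $\Omega$ and $n-3$ points outside $\Omega$.
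\end{itemize}
We claim that $\rho$ has finite image on the fundamental group of each connected component of $q^{-1}(W)$. Such a component is a manifold, so any loop in it can be moved into $Y^\circ$. The loop then projects to a braid in $W\cap|D|^\circ$.

In case (1), these braids lie in the product of the commuting braid groups of the discs $\Omega_i$. In case (2), since $h$ vanishes on them, they lie in the product of $H_\Omega$ and the braid group of $\Omega$. (Here the discs are carried to the base point by an isotopy.) All these factors have finite image by Proposition~\ref{outside}. This proves the claim.

\smallskip
\emph{Step 3: a line of divisors with a triple point.} Fix $P\in C$. The linear subspace $3P+|D-3P|$ of $|D|$ has dimension $n-3-g\geq5$. The divisors having a point of multiplicity at least $n-2$ form a set of dimension at most $3$. So we can choose a line
$$L=\{3P+D_s\}_{s\in\P^1}\subset3P+|D-3P|$$
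which avoids this set, and such that $P\in D_s$ for exactly one value $s=s_0$.

Put $E=q^{-1}(L)$. The map $q$ is a surjection from a projective manifold onto a projective space, and $L$ is a linear subspace of positive dimension. By the generalized Bertini theorem \cite[\S\S1--2]{FL}, $E$ is connected and $\pi_1(E)\to\pi_1(Y)$ is onto.

Let $E'$ be a desingularization of a component of $E$. If $E'$ maps to a point of $L$, it maps into $q^{-1}(W)$ for some $W$ of type (1). So $\rho$ has finite image on $\pi_1(E')$.

Otherwise $E'$ maps onto $L$. Let $L'\subset L$ be the complement of a small closed disc around $s_0$. The preimage of $L'$ in $E'$ is homotopy equivalent to the complement of the fibre over $s_0$. It is therefore connected, and its fundamental group surjects onto $\pi_1(E')$. The divisors $D_s$, for $s\in L'$, all avoid some small disc $\Omega$ around $P$. So $L'$ lies in a set $W$ of type (2), and again $\rho$ has finite image on $\pi_1(E')$.

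Lemma~\ref{string} shows that $\rho$ has finite image on $\pi_1(Y)$.
\end{proof}

\subsection{Iterating the construction: proof of Theorem~\ref{main}}

Let $E_0$ be an elliptic curve, and let $S_0$ be a K3 surface with a fixed point free involution $\iota$. Let $Z_0$ be a smooth hyperplane section of the threefold $(E_0\times S_0)/\la(-1,\iota)\ra$. Its fundamental group is
$$\pi_0=\Z^2\rtimes\{\pm1\}.$$
This group has finite Abelianization and infinite profinite completion.

Apply Theorem~\ref{transfer} to $Z_0$ with $p=3$. We get a surface $Z_1$ whose fundamental group is $0$-finite and $5$-finite, and has infinite profinite completion. Being $0$-finite, it has finite Abelianization.

So we may apply Theorem~\ref{transfer} to $Z_1$ with $p=5$. The fundamental group of the resulting surface is $\ell$-finite for $\ell\neq5$ by (a), and $5$-finite by (b). It has infinite profinite completion by (c). \qed

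\subsection{A class in degree two: proof of Theorem~\ref{charp}}

Apply the construction to $Z=Z_0$, so that $\pi=\pi_0$. Put $k=\F_p(x,y)$, and let $\chi:\Z^2\to k^\times$ be the character $\chi(a,b)=x^ay^b$. Let $V=k^2$, where $\Z^2$ acts by ${\rm diag}(\chi,\chi^{-1})$ and $-1$ exchanges the coordinates. The map $\pi\to\GL(V)/\{\pm1\}$ is injective. By Lemma~\ref{monodromy}(iii), $\phi_V$ has infinite image, which gives (a). Assertion (b) is Theorem~\ref{transfer}(a). Both are preserved when we pass to a finite cover of $X$.

The preimage of $\phi_V(\G)$ in $\GL(H_V)$ is residually finite, so it has a finite index subgroup not containing $-1$. Also, finite index subgroups of $\G$ have finite Abelianization. After replacing $X$ by a finite cover, we may therefore assume that $\phi_V$ lifts to a representation
$$\psi:\pi_1(X)\longrightarrow\SL(H_V).$$
We show that the induced map
$$\psi_*:H_2(\pi_1(X),\Q)\longrightarrow H_2(\SL_\infty(k),\Q)=K_2(k)\otimes\Q$$
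is not zero. This implies (c).

Fix an arc $e$. By Lemma~\ref{vanishing}, $\bar\Phi_e/\bar N_e$ is a quotient of $\pi$. By Lemma~\ref{monodromy}(iii), the map $\Phi_e\to\pi$ factors through $\bar\Phi_e$. Hence $\bar\Phi_e/\bar N_e=\pi$. The kernel $\bar N_e$ is locally finite by Proposition~\ref{exponent}.

The group $\Phi_e$ preserves the filtration
$$V\otimes\tilde e\ \subset\ \{\xi\in H_V:\la\xi,\tilde e\ra=0\}\ \subset\ H_V .$$
The first and last graded pieces are copies of $V$, on which $\Phi_e$ acts through $\pi$ up to sign. The middle piece is $H_1(C'',\V)^-$, where $C''$ is obtained from $C'$ by surgery along $\tilde e$. The surface $C''$ is a double cover of $C$ branched at the $n-2$ other points. Elements of $\Phi_e$ come from isotopies fixing those points, so they act on the middle piece by $\pm1$.

We can thus choose a finite index subgroup $\Lambda\subset\bar\Phi_e\cap\pi_1(X)$ on which all these signs are trivial, and whose image in $\pi$ is $(r\Z)^2$ for some $r\geq1$. In a suitable basis, $\psi|_\Lambda$ is upper triangular with diagonal
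$$(\chi,\chi^{-1},1,\dots,1,\chi,\chi^{-1}).$$

Locally finite groups are rationally acyclic. So $H_2(\Lambda,\Q)=H_2((r\Z)^2,\Q)=\Q$. For the same reason, as $k$ has characteristic $p$, the triangular subgroup of $\SL(H_V)$ has the same rational homology as the diagonal subgroup. It follows that $\psi_*$ sends a generator of $H_2(\Lambda,\Q)$ to the class of the pair of commuting matrices
$${\rm diag}(x^r,x^{-r},1,\dots,1,x^r,x^{-r}),\qquad{\rm diag}(y^r,y^{-r},1,\dots,1,y^r,y^{-r}).$$
For two diagonal matrices of determinant $1$ with entries $u_i$ and $w_i$, this class is $\pm\sum_i\{u_i,w_i\}$ \cite[\S8]{Mi}. Here it is $\pm4r^2\{x,y\}$. The tame symbol of $\{x,y\}$ along $x=0$ is $y^{\pm1}$, which has infinite order. So the class is not zero in $K_2(k)\otimes\Q$. \qed

\begin{rema}
Let $\mathcal P$ be a finite set of odd primes. Take the product of the surface of Theorem~\ref{main} with the surfaces of Theorem~\ref{charp} for $p\in\mathcal P$, and cut it by hyperplanes. This gives a surface with infinite algebraic fundamental group, whose fundamental group has representations with infinite image exactly in the characteristics belonging to $\mathcal P$. Our method does not treat the prime $2$ in this way.
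\end{rema}

\end{document}
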